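\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ph}{\varphi}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Validity and breakdown of the Gross--Pitaevskii equation\\ for confined bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dynamics of confined bosons in the Gross--Pitaevskii limit. For data with bounded energy per particle, we derive the Gross--Pitaevskii equation in every bounded open subset of $\R^2$, on the periodic square, and in every bounded Lipschitz domain of $\R^3$. Hard cores and microscopically rough walls are allowed. We then show that the energy bound cannot be removed. On the periodic square a single fast particle changes the macroscopic motion of the gas. As a result, a change of size $(N^{-1}\log N)^{1/2}$ in the orbital of a factorized state can destroy complete condensation at later times.
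\end{abstract}

\section{Introduction}

A dilute Bose gas at very low temperature forms a condensate, whose motion is expected to follow the Gross--Pitaevskii equation. Derivations of this equation from quantum mechanics use two inputs: a bound on the energy of the initial state, and information on Schr\"odinger waves in the region occupied by the gas. Kirkpatrick, Schlein and Staffilani \cite{KSS} treated the periodic square, where the second input comes from counting lattice points. They left open other containers, three-dimensional boxes, and the Gross--Pitaevskii scaling, in which the planar scattering length is exponentially small. We examine both inputs in this scaling. The shape of the container turns out to matter very little, while the energy bound is essential.

\medskip

Let $\Lambda$ be one of the following:
\begin{itemize}
\item[(a)] an arbitrary bounded open subset of $\R^2$;
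\item[(b)] the periodic square $\T^2=(\R/\mathbb Z)^2$, in which case $H^1_0$ means $H^1$;
\item[(c)] a bounded Lipschitz domain in $\R^3$.
\end{itemize}
We write $d$ for its dimension. The particles move in an open set $\Lambda_N\subset\Lambda$. We assume only that each compact subset of $\Lambda$ lies in $\Lambda_N$ for large $N$. One may take $\Lambda_N=\Lambda$.

Let $V:\R^d\to[0,\infty]$ be measurable, radial, supported in the unit ball and not almost everywhere zero. Let $\mathfrak a>0$ be the scattering length of $-\Delta+V/2$, and put
\[
V_N(x)=\varepsilon^{-2}V(x/\varepsilon),\qquad
(\varepsilon,b_0)=\begin{cases}(e^{-N},\,4\pi)&\text{if } d=2,\\ (N^{-1},\,8\pi\mathfrak a)&\text{if } d=3.\end{cases}
\]
We consider the quadratic form
\begin{equation}\label{eq:form}
\fh_n(\psi)=\int\sum_{j=1}^n|\nabla_j\psi|^2+\sum_{i<j}^nV_N(x_i-x_j)|\psi|^2 .
\end{equation}
Its domain $Q_n$ consists of the symmetric $\psi\in H^1_0(\Lambda_N^n)$ with $\fh_n(\psi)<\infty$. It defines a self-adjoint operator $H_n$ on the $L^2$-closure of $Q_n$. We set $\psi_{N,t}=e^{-itH_N}\psi_N$. The $k$-particle marginal $\gamma^{(k)}_{N,t}$ is the partial trace of $|\psi_{N,t}\ra\la\psi_{N,t}|$ over $N-k$ particles. A \emph{weak solution} of
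\begin{equation}\label{eq:nls}
i\partial_t\ph_t=-\Delta\ph_t+b_0|\ph_t|^2\ph_t
\end{equation}
is an $L^2$-continuous curve, locally bounded in $H^1_0(\Lambda)$, which satisfies \eqref{eq:nls} in $H^{-1}(\Lambda)$.

\begin{theorem}\label{thm:main}
Let $\Lambda$, $\Lambda_N$ and $V$ be as above. Suppose that the unit vectors $\psi_N\in Q_N$
\begin{itemize}
\item have bounded energy per particle, $\sup_N\fh_N(\psi_N)/N<\infty$, and
\item are condensed, $\tr\big|\gamma^{(1)}_{N,0}-|\ph\ra\la\ph|\big|\to0$ for some $\ph\in L^2(\Lambda)$.
\end{itemize}
Then \eqref{eq:nls} has exactly one global weak solution with $\ph_0=\ph$. For all $t\in\R$ and $k\ge1$,
\begin{equation}\label{eq:claim}
\tr\Big|\gamma^{(k)}_{N,t}-|\ph_t\ra\la\ph_t|^{\otimes k}\Big|\to0\qquad\text{as }N\to\infty.
\end{equation}
\end{theorem}

{\it Remark.} Every normalized $\ph\in H^1_0(\Lambda)$ occurs, by Lemma \ref{lm:jastrow} and a diagonal argument. If $V$ is bounded and $\ph\in C_c^\infty(\Lambda)$, that lemma and unitarity also give \eqref{eq:claim} for $\psi_N=\ph^{\otimes N}$.

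\medskip

Our second result shows that this conclusion is unstable. We write points of $\T^2$ as $x=(r,s)$ and put $\bar\rho_t(s)=\int_\T|\ph_t(r,s)|^2dr$.

\begin{theorem}\label{thm:fail}
Let $\Lambda=\T^2$, let $V$ be bounded, and let $\ph$ be a normalized trigonometric polynomial. There are normalized trigonometric polynomials $\ph_N$ with
\[ \|\ph_N-\ph\|_\infty\le C(N^{-1}\log N)^{1/2}\]
such that the evolution of $\psi_N=\ph_N^{\otimes N}$ satisfies
\begin{equation}\label{eq:fail}
\limsup_{N\to\infty}\big\|\gamma^{(1)}_{N,t}\big\|_{\rm op}<1
\end{equation}
at every time $t$ for which $\min\bar\rho_t>\min\bar\rho_0$.
\end{theorem}

{\it Remark.} By \eqref{eq:fail}, the gas is not completely condensed in any orbital. For an example take $\ph=\sqrt{2/3}\,(1-\cos2\pi s)$. Then $\ph_t=\ph+it(\ph''-4\pi\ph^3)+O(t^2)$ uniformly. The function $\ph$ is real and vanishes only at $s=0$, where $\ph''\ne0$. Hence $|\ph_t|\ge c|t|$, and \eqref{eq:fail} holds for all small $t\ne0$.

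\medskip

The mechanism behind Theorem \ref{thm:fail} is two-dimensional. Two slow particles develop a correlation that lowers their coupling from $\int V_N=\int V$ to $4\pi/N$. A sufficiently fast particle develops no such correlation. If it runs along a closed geodesic, it acts on each of the other particles as a line potential of strength $\int V$. Its interaction energy is then comparable with the energy of the whole gas. The states $\ph_N^{\otimes N}$ contain one such particle with probability close to $1/e$, and none with probability close to $1/e$.

\medskip

On $\R^3$, equation \eqref{eq:nls} was derived by Erd\H{o}s, Schlein and Yau \cite{ESY}, and by other methods in \cite{Pi2,BOS,BS}. Pickl's preprint \cite{Pi1} states a result that includes hard spheres, for regular solutions and for data whose energy per particle converges to the Gross--Pitaevskii energy. Jeblick, Leopold and Pickl \cite{JLP} treated the exponential scaling on $\R^2$, for bounded $V$, for $H^3$ solutions and with the same condition on the energy. Three-dimensional and irrational tori were treated, for softer scalings, in \cite{So,HS}. We know of no earlier derivation in general containers, and of no counterexample like Theorem \ref{thm:fail}.

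\medskip

Our proof of Theorem \ref{thm:main} uses only the quadratic form \eqref{eq:form}, so it needs no elliptic regularity. We dress the annihilation operators with Dyson's nearest-neighbour function \cite{D} and compute their commutator with $H_N$. The calculation is related to the homogenization of perforated domains \cite{CM}. As in \cite{AN,CHPS,ALR}, the quantum de Finetti theorem then turns limit points into measures. A superposition principle reduces their uniqueness to that of weak solutions of \eqref{eq:nls}.

In the plane, uniqueness of weak solutions is classical \cite{Vl}. In three dimensions it is known on closed manifolds \cite{BGT} and on a model convex domain \cite{I}. On general smooth domains, Planchon \cite{Pl} proved global well-posedness in $H^s_0$ for $1<s\le3$. Section \ref{sec:unique} proves the uniqueness statement that we need, at $s=1$ and for Lipschitz domains. It builds on the two-particle virial identities of \cite{CKSTT,PV,Pl} and on the Yudovich-type argument of \cite{BGT}.

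\medskip

We obtain no rate in \eqref{eq:claim}. The orbitals in Theorem \ref{thm:fail} depend on $N$, and we do not know whether \eqref{eq:fail} can hold for one fixed continuous orbital. That theorem does not apply to the softer scaling of \cite{KSS}, where $\int V_N$ is of order $1/N$.

\section{Proof of Theorem \ref{thm:main}}

Let $P_\lambda$ be the spectral projection of $H_n$ onto $[0,\lambda N]$. We extend it by zero to the space $L^2_s(\Lambda^n)$ of all symmetric functions. For $u\in L^2(\Lambda)$ write $\mathcal O(u)=\{e^{i\theta}u:\theta\in\R\}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By complex conjugation it suffices to consider $t\in[0,T]$.

\medskip
{\it Step 1. Energy cutoff.} As in \cite{ESY}, we first replace $\psi_N$ by $\psi^\kappa_N=P_\kappa\psi_N/\|P_\kappa\psi_N\|$ with $\kappa$ large. The energy bound gives
\begin{equation}\label{eq:cut}
\|\psi_{N,t}-\psi^\kappa_{N,t}\|\le C\kappa^{-1/2}\qquad\text{for all $N$ and $t$.}
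\end{equation}

{\it Step 2. Compactness.} By Theorem \ref{thm:limit}, every subsequence has a further subsequence along which the marginals of $\psi^\kappa_{N,t}$ converge to $\int|u\ra\la u|^{\otimes k}d\mu_t(u)$. The probability measures $\mu_t$ are carried by
\[ \cK=\{u\in H^1_0(\Lambda):\ \|u\|=1,\ \|\nabla u\|^2\le\kappa\},\]
which is compact in $L^2$ and in $L^4$. For each $k$ we have $\la\ph^{\otimes k},\gamma^{(k)}_{N,0}\ph^{\otimes k}\ra\to1$. So \eqref{eq:cut} gives $\int|\la\ph,u\ra|^{2k}d\mu_0\ge1-C\kappa^{-1/2}$, with $C$ independent of $k$. Letting $k\to\infty$,
\begin{equation}\label{eq:mu0}
\mu_0(\mathcal O(\ph))\ge1-C\kappa^{-1/2}.
\end{equation}

{\it Step 3. The limiting dynamics.} We use the following superposition principle \cite[Theorem 7.1]{AT}. Suppose that a weakly continuous family $\nu_t$ of probability measures on $\R^{\mathbb N}$ solves the continuity equation for a Borel vector field $c$, tested against smooth cylindrical functions. Suppose that each component of $c$ is integrable for $d\nu_t\,dt$. Then the $\nu_t$ are the time marginals of a probability measure carried by integral curves of $c$.

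Choose $g_m\in C_c^\infty(\Lambda)$ dense in $H^1_0(\Lambda)$. The real and imaginary parts of $\la g_m,u\ra$ embed $\cK$ as a compact subset of $\R^{\mathbb N}$. In these coordinates the components of
\[X(u)=-i(-\Delta u+b_0|u|^2u)\]
are continuous on $\cK$. Theorem \ref{thm:limit} gives the continuity equation for polynomials, and hence for cylindrical $C^1$ functions. Almost every curve produced by the principle lies in $\cK$ at rational times, and therefore at all times. It is thus a weak solution of \eqref{eq:nls}. By \eqref{eq:mu0}, a weak solution with datum $\ph$ exists on $[0,T]$.

\medskip
{\it Step 4. Uniqueness.} Theorem \ref{thm:unique} shows that the only weak solution starting from $e^{i\theta}\ph$ is $e^{i\theta}\ph_t$. Therefore $\mu_t(\mathcal O(\ph_t))\ge1-C\kappa^{-1/2}$.

\medskip
{\it Step 5. Removal of the cutoff.} By Step 4 and \eqref{eq:cut}, the upper limit of the left side of \eqref{eq:claim} is at most $C\kappa^{-1/2}$. Now let $\kappa\to\infty$.
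\end{proof}

\section{Commutator estimates}\label{sec:comm}

In this section $|n-N|$ is bounded and $g\in C_c^\infty(\Lambda)$ is fixed. Set
\[
(\ell,\delta)=(N^{-2},N^{-5/2})\ \text{ if } d=2,\qquad (\ell,\delta)=(N^{-3/4},N^{-5/6})\ \text{ if } d=3 .
\]
Thus $\delta=(N\ell^d)^{1/p}$, with $p=6/5$ and $p=3/2$ respectively, and $\delta/\ell\to0$.

Let $f$ minimize $\int_{|x|<\ell}(2|\nabla f|^2+V_Nf^2)$ subject to $f=1$ for $|x|\ge\ell$, and let $e_N$ be the minimum. By \cite[Appendix C]{LSSY}, $f$ is radial and nondecreasing, with $0\le f\le1$. With $a=\varepsilon\mathfrak a$, the minimum equals $4\pi/\log(\ell/a)$ for $d=2$ and $8\pi a/(1-a/\ell)$ for $d=3$. Hence $Ne_N\to b_0$. If $\sigma$ is the uniform probability measure on $\{|x|=\ell\}$, the Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
\int\big(2\nabla f\cdot\nabla\eta+V_Nf\eta\big)=e_N\int\eta\,d\sigma
\qquad(\eta\in H^1,\ V_N^{1/2}\eta\in L^2).
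\end{equation}

Write an $n$-particle configuration as $(x,Y)$, with $Y=(y_1,\dots,y_{n-1})$. Abbreviate $f_j=f(x-y_j)$, $\nabla f_j=(\nabla f)(x-y_j)$, $V_j=V_N(x-y_j)$ and $\nabla_j=\nabla_{y_j}$. Put $F=\min_jf_j$, and define
\[
(B_g\Phi)(x,Y)=g(x)F(x,Y)\Phi(Y),\qquad (A_g\Psi)(Y)=\int\bar g(x)F(x,Y)\Psi(x,Y)\,dx .
\]
Let $\theta_j$ be the indicator of the event that $y_j$ is the point of $Y$ nearest to $x$. Then
\[\nabla_xF=\sum_j\theta_j\nabla f_j,\qquad \nabla_jF=-\theta_j\nabla f_j,\qquad V_jF^2\le V_jf_j^2.\]
So, for large $N$, the operator $A_g$ maps $Q_n$ into $Q_{n-1}$, and the symmetrization of $B_g$ maps $Q_{n-1}$ into $Q_n$.

Let $a_g\Psi=\int\bar g\Psi\,dx$ be the undressed operator. We have $F=1$ outside $\cS=\{\dist(x,Y)<\ell\}$. Therefore
\begin{equation}\label{eq:dress}
\|A_g-a_g\|_{\rm op}\le C(N\ell^d)^{1/2}\to0 .
\end{equation}

We use the one-particle form
\[
\fh^x(\Theta,\Psi)=\int\nabla_x\bar\Theta\cdot\nabla_x\Psi+\tfrac12\sum_jV_j\bar\Theta\Psi ,
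\]
and the norms $\|\Psi\|_x^2=\|\Psi\|^2+\fh^x(\Psi)$ and $\|\Psi\|_E^2=\|\Psi\|^2+\fh_n(\Psi)/N$. For symmetric $\Psi$ one has $\fh^x(\Psi)=\fh_n(\Psi)/n$. Also $\|B_g\Phi\|_x\le C\|\Phi\|$.

Finally, fix a smooth radial probability density $\omega$ supported in the unit ball. For $0<R<1/4$ put
\[\omega_R=R^{-d}\omega(\cdot/R),\qquad \rho_R(x,Y)=N^{-1}\sum_j\omega_R(x-y_j).\]
Below, $C$ is independent of $N$ and $R$. The symbol $o(1)$ refers to $N\to\infty$ at fixed $R$, uniformly in the wave functions.

\begin{proposition}\label{prop:one}
Let $\Phi\in Q_{n-1}$ and $\|\Psi\|_x<\infty$, where $\Psi$ need not be symmetric. Then
\[
\Big|\fh^x(B_g\Phi,\Psi)-\big\la(-\Delta g+\tfrac{b_0}2\rho_Rg)\Phi,\Psi\big\ra\Big|\le\big(o(1)+CR^{1/2}\big)\|\Phi\|_E\|\Psi\|_x .
\]
\end{proposition}

\begin{proof}
Normalize both norms to one. Let $\chi_j(Y)\in[0,1]$ be a $C\ell^{-1}$-Lipschitz function of $\min_{i\ne j}|y_i-y_j|$. We take it equal to $0$ when this distance is at most $2\ell$, and to $1$ when it is at least $3\ell$. If $\chi_j>0$ and $|x-y_j|<\ell$, then $\theta_j=1$ and $F=f_j$. Lemma \ref{lm:sob} gives
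\begin{equation}\label{eq:rare}
\|1_\cS\Psi\|^2\le C\delta,\qquad\int\big(1-\chi_j+\ell^2|\nabla_j\chi_j|^2\big)|\Phi|^2\le C\delta .
\end{equation}

We have
\[
\fh^x(B_g\Phi,\Psi)=\int F\bar\Phi\,\nabla\bar g\cdot\nabla_x\Psi+\sum_j\int\bar g\bar\Phi\big(\theta_j\nabla f_j\cdot\nabla_x\Psi+\tfrac12V_jF\Psi\big).
\]
The first term is $\la(-\Delta g)\Phi,\Psi\ra+o(1)$. In the second we insert $\chi_j$. Since $\sum_j\theta_j=1$, the Schwarz inequality bounds the error by
\begin{equation}\label{eq:insert}
C\Big(\sum_j\int(1-\chi_j)|\Phi|^2\big(|\nabla f_j|^2+V_jf_j^2\big)\Big)^{1/2}\fh^x(\Psi)^{1/2}\le C(Ne_N\delta)^{1/2}.
\end{equation}
What remains is
\[
\cM=\sum_j\int\chi_j\bar g\bar\Phi\big(\nabla f_j\cdot\nabla_x\Psi+\tfrac12V_jf_j\Psi\big).
\]
Apply \eqref{eq:EL} in the variable $x$ with $\eta=\bar g\Psi$. This gives
\[
\cM=\frac{e_N}2\sum_j\int\chi_j\bar\Phi\int\bar g\Psi\,d\sigma(x-y_j)\,dY-\sum_j\int\chi_j\bar\Phi\Psi\,\nabla\bar g\cdot\nabla f_j .
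\]
The functions $\chi_j\nabla f_j$ have disjoint supports in $\cS$. So the last sum is at most $C(Ne_N)^{1/2}\|1_\cS\Psi\|=o(1)$.

Next write $\sigma-\omega_R=\dv\mathbf E$, with $\mathbf E$ radial. Gauss' law gives $|\mathbf E|\le C(\ell+|x|)^{1-d}1_{|x|\le R}$. The error made in replacing $\sigma$ by $\omega_R$ is at most
\[
Ce_N\Big\|\Phi\sum_j\chi_j\mathbf E(x-y_j)\Big\|\,\|\nabla_x(\bar g\Psi)\|.
\]
Its square is bounded by
\[
Ce_N^2N\|\mathbf E\|_2^2+Ce_N^2N^2\int(|\mathbf E|*|\mathbf E|)(y_1-y_2)\,|\Phi|^2 .
\]
The first term is $O(N^{-1}\log N)$ for $d=2$ and $O((N\ell)^{-1})$ for $d=3$. By Lemma \ref{lm:sob} and Young's inequality, the second is at most
\[C\big\||\mathbf E|*|\mathbf E|\big\|_{3/2}\le C\|\mathbf E\|_{6/5}^2\le CR.\]
Since $\omega_R$ is bounded, \eqref{eq:rare} now lets us remove the factors $\chi_j$. We obtain
\begin{equation}\label{eq:M}
\cM=\tfrac{b_0}2\la\rho_Rg\Phi,\Psi\ra+o(1)+O(R^{1/2}),
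\end{equation}
which proves the proposition.
\end{proof}

The commutator of $A_g$ with the Hamiltonian is the form
\[\cC_g(\Phi,\Psi)=\fh_n(B_g\Phi,\Psi)-\fh_{n-1}(\Phi,A_g\Psi).\]

\begin{proposition}\label{prop:comm}
For $\Phi\in Q_{n-1}$ and $\Psi\in Q_n$,
\[
\Big|\cC_g(\Phi,\Psi)-\big\la(-\Delta g+b_0\rho_Rg)\Phi,\Psi\big\ra\Big|\le\big(o(1)+CR^{1/2}\big)\|\Phi\|_E\|\Psi\|_E .
\]
In particular, $|\cC_g(\Phi,\Psi)|\le C\|\Phi\|_E\|\Psi\|_E$ for large $N$.
\end{proposition}

\begin{proof}
Normalize as before. The interactions among the $y_j$ cancel, and so do the terms containing $\nabla_j\bar\Phi\cdot\nabla_j\Psi$. Hence $\cC_g=\fh^x(B_g\Phi,\Psi)+J_1+J_2$, where
\[
J_1=\sum_j\int\bar g\bar\Phi\big(-\theta_j\nabla f_j\cdot\nabla_j\Psi+\tfrac12V_jF\Psi\big),\qquad
J_2=\sum_j\int\bar g\Psi\,\theta_j\nabla f_j\cdot\nabla_j\bar\Phi .
\]
By the Schwarz inequality, $|J_2|\le C\|1_\cS\Psi\|\,(e_N\sum_j\|\nabla_j\Phi\|^2)^{1/2}=o(1)$.

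In a generic configuration, a point is the nearest neighbour of at most $12$ others. Exchanging $x$ with $y_j$ and using the symmetry of $\Psi$, we find
\[\sum_j\int_\cS\theta_j|\nabla_j\Psi|^2\le12\,\|\nabla_x\Psi\|^2.\]
So we may insert $\chi_j$ into $J_1$ as in \eqref{eq:insert}. This yields
\[
J_1=\cM-\sum_j\int\chi_j\bar g\bar\Phi\,\nabla f_j\cdot(\nabla_x+\nabla_j)\Psi+o(1).
\]
The operator $\nabla_x+\nabla_j$ annihilates functions of $x-y_j$. We can therefore move it onto $\chi_j\bar g\bar\Phi$. The resulting integrands have disjoint supports in $\cS$. By \eqref{eq:rare}, their sum is at most
\[C\|1_\cS\Psi\|(Ne_N)^{1/2}(1+\delta^{1/2}\ell^{-1})\le C(\delta^{1/2}+\delta/\ell)=o(1).\]
Thus $J_1=\cM+o(1)$. The claim follows from \eqref{eq:M} and Proposition \ref{prop:one}.
\end{proof}

\section{A-priori bounds and convergence of the marginals}

We regard $a_g$ as an operator between symmetric spaces. Its adjoint $a_g^*\Phi$ is the symmetrization of $g\otimes\Phi$.

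\begin{lemma}\label{lm:window}
Let $\mathcal W$ be a fixed product of operators $a_g$ and $a_g^*$ with $g\in L^2(\Lambda)$. If $0<\lambda<\lambda'$, then $\|(1-P_{\lambda'})\mathcal WP_\lambda\|_{\rm op}\to0$.
\end{lemma}

\begin{proof}
By inserting intermediate thresholds, we reduce to one factor. By density we take $g\in C_c^\infty$, and by \eqref{eq:dress} we replace $a_g$ by $A_g$.

Let $Z=(1-P_{\lambda'})A_gP_\lambda$, and let $\Psi=P_\lambda\Psi$ be a unit vector. Put $\Phi=H_{n-1}^{-1}Z\Psi$. Then $\|\Phi\|\le\|Z\|/(\lambda'N)$ and $\|\Phi\|_E\le C\|Z\|/N$. Consequently
\[
\|Z\Psi\|^2=\fh_{n-1}(\Phi,A_g\Psi)=\la\Phi,ZH_n\Psi\ra-\cC_g(\Phi,\Psi)\le\frac\lambda{\lambda'}\|Z\|^2+\frac CN\|Z\| .
\]
Hence $\|Z\|\le C/N$. For $A_g^*$, exchange the roles of $\Phi$ and $\Psi$.
\end{proof}

\begin{theorem}\label{thm:limit}
Let $\psi_N=P_\kappa\psi_N$ be unit vectors. Every subsequence has a further subsequence along which, for all $k$ and $t$,
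\[\gamma^{(k)}_{N,t}\to\int|u\ra\la u|^{\otimes k}d\mu_t(u)\qquad\text{in trace norm.}\]
The $\mu_t$ form a weakly continuous family of phase-invariant probability measures on $\cK$. If $q$ is a polynomial in finitely many $\la g,u\ra$ and $\la u,g\ra$, with $g\in C_c^\infty(\Lambda)$, then
\begin{equation}\label{eq:liou}
\int q\,d\mu_t-\int q\,d\mu_0=\int_0^t\!\!\int Dq(u)[X(u)]\,d\mu_\tau(u)\,d\tau .
\end{equation}
\end{theorem}

\begin{proof}
Put $P=P_{\kappa+1}$ and $\hat A_g=PA_gP$. The matrix elements of $\gamma^{(k)}_{N,t}$ are
\[m_N(t)=\la a_{g_1'}\cdots a_{g'_k}\psi_{N,t},\,a_{g_1}\cdots a_{g_k}\psi_{N,t}\ra .\]
Let $\hat m_N(t)$ be the same expression with each $a_g$ replaced by $\hat A_g$. By Lemma \ref{lm:window} and \eqref{eq:dress}, $m_N-\hat m_N\to0$ uniformly in $t$.

The operator $C_g=\hat A_gH_n-H_{n-1}\hat A_g$ has the form $\cC_g(P\,\cdot,P\,\cdot)$. So Proposition \ref{prop:comm} gives
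\begin{equation}\label{eq:CT}
\|C_g-PT_gP\|_{\rm op}\le o(1)+CR^{1/2},\qquad T_g\Psi=\int(-\Delta\bar g+b_0\rho_R\bar g)\Psi\,dx .
\end{equation}
The derivative $\hat m_N'$ is a sum of $2k$ terms. In each of them one factor $\hat A_g$ is replaced by $-iC_g$. Thus the $\hat m_N$ are uniformly Lipschitz.

Moreover $\tr(-\Delta)\gamma^{(1)}_{N,t}\le\kappa$, and $-\Delta$ has compact resolvent. The Arzel\`a--Ascoli theorem and a diagonal argument therefore give trace norm convergence along a subsequence, for all $k$ and $t$. The limits form a consistent family of bosonic states. By the quantum de Finetti theorem \cite{HM}, such a family equals $\int|u\ra\la u|^{\otimes k}d\mu_t$ for a unique phase-invariant probability measure $\mu_t$ on the unit sphere of $L^2(\Lambda)$.

To locate the support, let $v_i$ be an orthonormal basis of eigenfunctions of $-\Delta$ on $\Lambda$, with eigenvalues $\lambda_i$. Put $G=\sum_{i\le m}\lambda_ia_{v_i}^*a_{v_i}$. Then $G$ is bounded, and $0\le G\le H_N/N$ as forms. Lemma \ref{lm:window}, applied to $G^k\psi_{N,t}$, gives
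\[\la\psi_{N,t},G^{2k+1}\psi_{N,t}\ra\le\kappa\la\psi_{N,t},G^{2k}\psi_{N,t}\ra+o(1).\]
In the limit, $\int z^{2k+1}d\mu_t\le\kappa\int z^{2k}d\mu_t$, where $z(u)=\sum_{i\le m}\lambda_i|\la v_i,u\ra|^2$. Letting $k\to\infty$ shows that $z\le\kappa$ almost surely. Letting $m\to\infty$ gives $\mu_t(\cK)=1$. Weak continuity follows from the continuity of the moments.

It remains to identify $\hat m_N'$. We use \eqref{eq:CT} and move the factors on the left of $T_g$ to the other side of the scalar product. Lemma \ref{lm:window} and \eqref{eq:dress} then remove all projections and dressings. Up to $O(1/N)$, each resulting term is the expectation of a fixed bounded operator in $\gamma^{(k+1)}_{N,t}$. The term in which $a_{g_i}$ was replaced converges to
\[
-i\int\big\la g_i,-\Delta u+b_0(\omega_R*|u|^2)u\big\ra\prod_{j\ne i}\la g_j,u\ra\prod_j\la u,g_j'\ra\,d\mu_t(u).
\]
We integrate in time, let $N\to\infty$, and then let $R\to0$, using the compactness of $\cK$ in $L^4$. This gives \eqref{eq:liou} for monomials with equally many factors $\la g,u\ra$ and $\la u,g\ra$. For all other monomials, both sides vanish by phase invariance.
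\end{proof}

\section{Uniqueness for the limiting equation}\label{sec:unique}

\begin{theorem}\label{thm:unique}
In each of the cases {\rm(a), (b), (c)}, two weak solutions of \eqref{eq:nls} with the same initial datum coincide.
\end{theorem}

Let $u,v$ be two such solutions on $[0,T]$, and put $w=u-v$. Then
\begin{equation}\label{eq:diff}
\|w(t)\|^2\le C\int_0^t\!\!\int(|u|^2+|v|^2)|w|^2 .
\end{equation}
Constants may depend on the $H^1$ bounds of $u$ and $v$. It suffices to show that $w=0$ on an interval whose length depends only on these bounds.

\subsection{The case $d=2$}

We recall the argument of \cite{Vl}. For $q>2$ we have $\|u\|_{2q}^2\le Cq$, and likewise for $v$. Interpolation between $L^2$ and $L^4$ gives $\|w\|^2_{2q/(q-1)}\le C\|w\|^{2(1-2/q)}$. By H\"older's inequality and \eqref{eq:diff},
\[\|w(t)\|^2\le Cq\int_0^t\|w\|^{2(1-2/q)}.\]
Hence $\|w(t)\|^2\le(2Ct)^{q/2}$. For $t<1/(2C)$, let $q\to\infty$.

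\subsection{The case $d=3$}

Let $L$ be the Dirichlet Laplacian on $\Lambda$, with the positive sign, and let $L_2=L\otimes1+1\otimes L$. For $M\ge1$ put $k_M(z)=(1+M^2|z|^2)^{-7/2}$.

\begin{lemma}\label{lm:virial}
Let $Z\in L^\infty(I;D(L_2))$ solve $i\partial_tZ=L_2Z+\Gamma$ with $\Gamma\in L^\infty(I;L^2)$. Then
\[
\int_I\!\iint k_M(x-y)\big(M|(\nabla_x-\nabla_y)Z|^2+M^3|Z|^2\big)\le C\sup_I\|Z\|\|\nabla Z\|+C\int_I\big(\|\nabla Z\|^2+\|\Gamma\|\|\nabla Z\|\big),
\]
where $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is Lipschitz, there is $\mathbf n\in C_c^\infty(\R^3;\R^3)$ with $\mathbf n\cdot\nu\ge1$ almost everywhere on $\partial\Lambda$ \cite[Lemma 1.5.1.9]{Gr}. Here $\nu$ is the outer normal. Put $\varrho(z)=(M^{-2}+|z|^2)^{1/2}$ and
\[\mathbf Y(x,y)=\big(\nabla\varrho(x-y)-\mathbf n(x),\ -\nabla\varrho(x-y)-\mathbf n(y)\big).\]
Because $|\nabla\varrho|\le1$, we have $\mathbf Y\cdot\nu\le0$ almost everywhere on the boundary of the Lipschitz domain $\Lambda^2$.

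We first prove a Rellich inequality without using boundary traces. Let $\phi_\tau$ be the flow of $\mathbf Y$. By the divergence theorem, the mass in $\Lambda^2$ of a nonnegative density transported by $\phi_\tau$ does not decrease. So for $\tau>0$ the function $Z_\tau=Z\circ\phi_{-\tau}$ vanishes almost everywhere outside $\Lambda^2$, and it belongs to $H^1_0(\Lambda^2)$. Therefore
\[0\le\|\nabla(Z_\tau-Z)\|^2=\|\nabla Z_\tau\|^2-2\re\la L_2Z,Z_\tau\ra+\|\nabla Z\|^2 .\]
After a change of variables in the first term, we differentiate at $\tau=0^+$ and obtain
\[
2\re\la L_2Z,\mathbf Y\cdot\nabla Z\ra\ge2\re\int\partial_j\mathbf Y_k\,\partial_j\bar Z\,\partial_kZ-\int\dv\mathbf Y\,|\nabla Z|^2 .
\]
Let $D=\mathbf Y\cdot\nabla+\frac12\dv\mathbf Y$, which is antisymmetric. An integration by parts gives
\[
2\re\la L_2Z,DZ\ra\ge2\re\int\partial_j\mathbf Y_k\,\partial_j\bar Z\,\partial_kZ-\frac12\int(\Delta\dv\mathbf Y)|Z|^2 .
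\]
Now $\nabla^2\varrho\ge Mk_M$ and $-\Delta^2\varrho=15M^3k_M$. Hence the right side is at least
\[\iint k_M(x-y)\big(2M|(\nabla_x-\nabla_y)Z|^2+30M^3|Z|^2\big)-C\|\nabla Z\|^2.\]

Since $|\Delta\varrho(z)|\le3/|z|$, the Hardy and Poincar\'e inequalities give $\|DZ\|\le C\|\nabla Z\|$, uniformly in $M$. The curve $Z$ is Lipschitz in $L^2$ and continuous in $H^1_0$. So $\la Z,-iDZ\ra$ is Lipschitz, with derivative $2\re\la L_2Z+\Gamma,DZ\ra$. Integrating over $I$ proves the lemma.
\end{proof}

For dyadic $M$, write $u_M=1_{(M/2,M]}(\sqrt L)u$.

\begin{proposition}\label{prop:bil}
Let $u,w\in L^\infty(I;H^1_0)$. Suppose that $h=(i\partial_t-L)u\in L^\infty(I;L^2)$ and $h'=(i\partial_t-L)w\in L^\infty(I;H^{-1})$. Then, for $M\ge1$,
\[
\int_I\!\int|u_M|^2|w|^2\le CM\sup_I\|w\|^2\|u_M\|^2+C\int_I\big(\|w\|^2+\|h'\|_{H^{-1}}^2\big)\big(M^2\|u_M\|^2+\|h_M\|^2\big).
\]
\end{proposition}

\begin{proof}
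Put $\tilde u=(1+L/M^2)^2u_M$. The kernel of $(1+L/M^2)^{-2}$ is nonnegative and bounded by its Euclidean counterpart $M^3e^{-M|x-y|}/(8\pi)$, which has integral one. Therefore
\begin{equation}\label{eq:point}
|u_M(x)|^2\le CM^3\int k_M(x-y)|\tilde u(y)|^2dy .
\end{equation}
Let $\lambda=C_1M$ be as in Lemma \ref{lm:root}, and put $z=(L+\lambda^2)^{-1/2}w$. We apply that lemma with the weight $k_M(\cdot-y)$ and get
\[
\int|u_M|^2|w|^2\le CM^3\iint k_M(x-y)\big(|\nabla z(x)|^2+M^2|z(x)|^2\big)|\tilde u(y)|^2 .
\]
Set $Z=z\otimes\tilde u$ and $Z'=z\otimes M^{-2}L\tilde u$. Then
\[|\nabla z\otimes\tilde u|\le|(\nabla_x-\nabla_y)Z|+|z\otimes\nabla\tilde u|.\]
Since $|\Delta k_M|\le CM^2k_M$, an integration by parts in $y$ gives
\[\int k_M|\nabla\tilde u|^2\le C\int k_M\big(M^2|\tilde u|^2+M^{-2}|L\tilde u|^2\big).\]
Consequently
\[
\int|u_M|^2|w|^2\le CM^2\iint k_M(x-y)\big(M|(\nabla_x-\nabla_y)Z|^2+M^3|Z|^2+M^3|Z'|^2\big).
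\]
Both $Z$ and $Z'$ satisfy the hypotheses of Lemma \ref{lm:virial}. For each of them,
\[
M\|Z\|+\|\nabla Z\|\le C\|w\|\|u_M\|,\qquad\|\Gamma\|\le C\|h'\|_{H^{-1}}\|u_M\|+CM^{-1}\|w\|\|h_M\| .
\]
The proposition follows from that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique} for $d=3$]
The function $h=b_0|u|^2u$ is bounded in $L^2$. For $h'=b_0(|u|^2u-|v|^2v)$ we have $\|h'\|_{H^{-1}}\le C\|h'\|_{6/5}\le C\|w\|$.

Let $m$ be large and let $1\le M_0<2^m$ be dyadic. We split $u$ into the frequencies up to $M_0$, those in $(M_0,2^m]$, and those above $2^m$. By \eqref{eq:point}, $\|u_M\|_\infty\le CM^{3/2}\|u_M\|$, and so $\|u_{\le M_0}\|_\infty^2\le CM_0$. For the high part,
\[\int|u_{>2^m}|^2|w|^2\le\|u_{>2^m}\|_3^2\|w\|_6^2\le C2^{-m}.\]
The square of the middle part is at most $m\sum_{M_0<M\le2^m}|u_M|^2$, and we apply Proposition \ref{prop:bil} to each term. We treat $v$ in the same way. With $y(t)=\sup_{[0,t]}\|w\|^2$ and $t\le1$, inequality \eqref{eq:diff} becomes
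\[
y(t)\le C_2(M_0+m)\int_0^ty+C_2\frac m{M_0}\,y(t)+C_22^{-m}.
\]
Choose $M_0\in[2C_2m,4C_2m]$ and absorb the second term. Gronwall's lemma gives $y(t)\le C2^{-m}e^{Cmt}$. For $t<(\log2)/C$, let $m\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:fail}}

Now $\Lambda=\T^2$ and $V$ is bounded. The solution $\ph_t$ is smooth and conserves
\[\mathcal E(\ph_t)=\|\nabla\ph_t\|^2+2\pi\int|\ph_t|^4.\]
Put $W(s)=\int V_N(r,s)\,dr$. This function is nonnegative and supported in $|s|\le e^{-N}$, and $\int W=b:=\int V>0$.

Let $\zeta_N(s)$ be the $L^2$-normalized Dirichlet kernel of degree $\lfloor\log N\rfloor$, centred at a minimum point of $\bar\rho_0$. Then $|\zeta_N|^2$ is an approximate identity, $\|\zeta_N\|_\infty^2\le C\log N$ and $\|\zeta_N'\|\le C\log N$.

We couple $N-1$ bosons at $x_j=(r_j,s_j)$ to one particle on the circle, and define
\[
\bar H=-\partial_s^2+H_{N-1}+\sum_jW(s-s_j),\qquad\Xi_t=e^{-it\bar H}\big(\zeta_N\otimes\ph^{\otimes(N-1)}\big).
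\]
Since $V$ is bounded, we may let $H_N$ act on functions without symmetry.

\begin{lemma}\label{lm:avg}
Fix $N$ and let $K\to\infty$ in $2\pi\mathbb Z$. Then, locally uniformly in $t$,
\[\Big\|e^{-itH_N}\big(e^{iKr}\zeta_N\otimes\ph^{\otimes(N-1)}\big)-e^{iKr-iK^2t}\,\Xi_t\Big\|\to0 .\]
\end{lemma}

\begin{proof}
Write $H_N=H_0+\mathcal V$, where $H_0$ is the free Hamiltonian and $\mathcal V$ is bounded. With $p=-i\partial_r$,
\[e^{-iKr}H_Ne^{iKr}=K^2+H_0+2Kp+\mathcal V.\]
In the interaction picture for $H_0+2Kp$, the equation is $i\dot y_K=\mathcal V_K(t)y_K$, where
\[\mathcal V_K(t)=e^{itH_0}e^{2iKtp}\,\mathcal V\,e^{-2iKtp}e^{-itH_0}.\]
The map $\tau\mapsto e^{i\tau p}\mathcal Ve^{-i\tau p}$ is periodic and strongly continuous. Its mean $\bar{\mathcal V}$ is obtained by replacing $V_N(x-x_j)$ with $W(s-s_j)$.

Let $\bar{\mathcal V}(t)=e^{itH_0}\bar{\mathcal V}e^{-itH_0}$, and let $y$ solve $i\dot y=\bar{\mathcal V}(t)y$ with the same datum. Approximating by step functions, we see that $\int_0^t(\mathcal V_K-\bar{\mathcal V})(\tau)y(\tau)\,d\tau\to0$ locally uniformly. Gronwall's lemma gives $y_K\to y$. The averaged evolution preserves independence of $r$, and on such functions it is generated by $\bar H$.
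\end{proof}

For a unit vector $u$ and $n$ bosons, let $\mathcal Q_n^u=n^{-1}\sum_j(1-|u\ra\la u|)_j$ be the fraction of particles outside $u$. The next proposition shows that the one extra particle drives a positive fraction of the bosons out of $\ph_t$.

\begin{proposition}\label{prop:obst}
If $\min\bar\rho_t>\min\bar\rho_0$, then $\liminf_N\la\Xi_t,\mathcal Q^{\ph_t}_{N-1}\Xi_t\ra>0$.
\end{proposition}

\begin{proof}
Let $J$ be the normalized state of Lemma \ref{lm:jastrow} for $N-1$ particles. Put $\Psi=e^{-it\bar H}(\zeta_N\otimes J)$. Then $\|\Psi-\Xi_t\|\to0$, and conservation of energy gives
\begin{equation}\label{eq:upper}
N^{-1}\la\Psi,\bar H\Psi\ra\le\mathcal E(\ph)+b\min\bar\rho_0+o(1).
\end{equation}
Suppose that $\la\Psi,\mathcal Q_{N-1}^{\ph_t}\Psi\ra\to0$ along a subsequence. Let $g=\ph_t$ and $\Phi=a_g\Psi$, where $a_g$ acts on a boson. Then both $\Psi$ and $B_g\Phi$ differ from $g\otimes\Phi$ by $o(1)$ in norm. The one-boson marginal of $\Phi$ tends to $|g\ra\la g|$.

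Since $\fh^x$ is nonnegative,
\[\fh^x(\Psi)\ge2\re\fh^x(B_g\Phi,\Psi)-\fh^x(B_g\Phi,B_g\Phi).\]
We apply Proposition \ref{prop:one} to both terms at fixed $s$, and integrate over $s$. The norms in its error term are bounded, by \eqref{eq:upper}. It follows that
\[
\liminf\fh^x(\Psi)\ge\|\nabla g\|^2+2\pi\int(\omega_R*|g|^2)|g|^2-CR^{1/2}.
\]
Letting $R\to0$, we obtain $\liminf N^{-1}\la\Psi,H_{N-1}\Psi\ra\ge\mathcal E(\ph_t)$.

Next let $W_R=b(2R)^{-1}1_{[-R,R]}$. For $\eta\in H^1(\T)$, the $C^{1/2}$ norm of $|\eta|^2$ is at most $C\|\eta\|_{H^1}^2$. Using this in the variable $s_1$, we find
\[|\la\Psi,(W-W_R)(s-s_1)\Psi\ra|\le CR^{1/2}.\]
Since $W_R$ is bounded, we may replace $\Psi$ by $g\otimes\Phi$ in its expectation. This gives
\[\la\Psi,W_R(s-s_1)\Psi\ra\ge\min(W_R*\bar\rho_t)-o(1)\ge b\min\bar\rho_t-o(1).\]
Altogether, $\liminf N^{-1}\la\Psi,\bar H\Psi\ra\ge\mathcal E(\ph_t)+b\min\bar\rho_t$. Since $\mathcal E(\ph_t)=\mathcal E(\ph)$, this contradicts \eqref{eq:upper}.
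\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
For large $K\in2\pi\mathbb Z$, the function $\xi=e^{iKr}\zeta_N(s)$ is orthogonal to $\ph$. Set
\[\ph_N=(1-N^{-1})^{1/2}\ph+N^{-1/2}\xi .\]
This function is normalized, and $\|\ph_N-\ph\|_\infty$ satisfies the stated bound. Expand $\ph_N^{\otimes N}=\sum_n\Theta_n$, where $\Theta_n$ contains exactly $n$ factors $\xi$. Both $\|\Theta_0\|^2$ and $\|\Theta_1\|^2$ tend to $1/e$. Write $\Theta_{n,t}=e^{-itH_N}\Theta_n$ and $\mathcal Q=\mathcal Q_N^{\ph_t}$.

We first keep $N$ fixed and let $K\to\infty$. The total momentum in the $r$ direction is conserved. On $\Theta_n$ its spectrum lies in $nK+[-CN,CN]$. Its commutator with $\mathcal Q$ is bounded, locally uniformly in $t$. Hence $\la\Theta_{n,t},\mathcal Q\Theta_{m,t}\ra\to0$ for $n\ne m$.

By Lemma \ref{lm:avg}, the vector $\Theta_{1,t}$ is asymptotic to
\[N^{-1/2}\|\Theta_1\|\sum_ie^{iKr_i-iK^2t}\,\Xi_t^{(i)},\]
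where $\Xi_t^{(i)}$ is $\Xi_t$ with particle $i$ as the extra particle. The matrix elements of $\mathcal Q$ between different summands tend to zero by the Riemann--Lebesgue lemma. All these limits are locally uniform in $t$. Since $\mathcal Q\ge0$, we can choose $K=K_N$ so large that
\[
\la\psi_{N,t},\mathcal Q\psi_{N,t}\ra\ge(1-N^{-1})\|\Theta_1\|^2\la\Xi_t,\mathcal Q_{N-1}^{\ph_t}\Xi_t\ra-N^{-1}\qquad\text{for }|t|\le N.
\]
Fix $t$ with $\min\bar\rho_t>\min\bar\rho_0$. Proposition \ref{prop:obst} now gives
\begin{equation}\label{eq:depl}
\liminf_N\la\psi_{N,t},\mathcal Q\psi_{N,t}\ra>0 .
\end{equation}

Suppose that \eqref{eq:fail} is false. Then along a subsequence there are unit vectors $u_N$ with $\mathcal Q_N^{u_N}\psi_{N,t}\to0$. The vector $\Theta_0$ is a multiple of $\ph^{\otimes N}$. So Theorem \ref{thm:main} with $k=2$, together with Lemma \ref{lm:jastrow}, shows that
\[\big\|\big(\mathcal Q_N^u-1+|\la u,\ph_t\ra|^2\big)\Theta_{0,t}\big\|\to0\]
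uniformly in the unit vector $u$. We take $u=u_N$ and pair with $\psi_{N,t}$. Since $\la\Theta_{0,t},\psi_{N,t}\ra=\|\Theta_0\|^2\to1/e$, we obtain $|\la u_N,\ph_t\ra|\to1$. Then $\|\mathcal Q_N^{u_N}-\mathcal Q\|_{\rm op}\to0$, which contradicts \eqref{eq:depl}.
\end{proof}

\appendix
\section{Auxiliary inequalities}

\begin{lemma}\label{lm:sob}
Let $p=3/2$ if $d=3$, and let $p>1$ if $d=2$. For $\eta\in H^1_0(\Lambda)$ and $U\in L^p$,
\[\int|U||\eta|^2\le C\|U\|_p\|\eta\|_{H^1}^2.\]
\end{lemma}

This follows from the H\"older and Sobolev inequalities. We apply it in one particle variable, with the others fixed.

\begin{lemma}\label{lm:jastrow}
Let $\ph\in C_c^\infty(\Lambda)$ be normalized and let $n\in\{N-1,N\}$. With $f$ as in Section \ref{sec:comm}, put $J=\ph^{\otimes n}\prod_{i<j}f(x_i-x_j)$. Then $\|J-\ph^{\otimes n}\|\to0$, and
\[\limsup N^{-1}\fh_n(J)\le\|\nabla\ph\|^2+\frac{b_0}2\int|\ph|^4 .\]
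\end{lemma}

\begin{proof}
Since $0\le f\le1$ and $f=1$ for $|x|\ge\ell$, we have $\|J-\ph^{\otimes n}\|^2\le CN^2\ell^d\to0$. Expand $|\nabla_1J|^2$ and bound the undifferentiated factors $f$ by one. The mixed terms contribute at most $CN\|\nabla f\|_1+CN^2\|\nabla f\|_1^2$. This tends to zero, because $\|\nabla f\|_1^2\le C\ell^de_N$. The remaining terms, together with the potential energy per particle, are at most
\[
\|\nabla\ph\|^2+\frac{n-1}2\iint(2|\nabla f|^2+V_Nf^2)(x-y)|\ph(x)|^2|\ph(y)|^2 .
\]
The claim follows from $Ne_N\to b_0$.
\end{proof}

\begin{lemma}\label{lm:root}
There are constants $C_1$ and $C$ with the following property. If $M\ge1$, $\lambda=C_1M$, $y\in\R^3$ and $z\in D(L)$, then
\[
\int k_M(x-y)\big|(L+\lambda^2)^{1/2}z\big|^2dx\le C\int k_M(x-y)\big(|\nabla z|^2+M^2|z|^2\big)dx .
\]
\end{lemma}

\begin{proof}
Write $k_M(\cdot-y)=e^{2\beta}$, so that $|\nabla\beta|^2+|\Delta\beta|\le CM^2$. Let $S=(L+\lambda^2)^{1/2}$ with $\lambda\ge M$. Then $e^\beta S^2e^{-\beta}=S^2+E$, where
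\[E=2\nabla\beta\cdot\nabla+\Delta\beta-|\nabla\beta|^2,\qquad\|E\eta\|\le C'M\|S\eta\|.\]
Take $C_1=\max(1,2C')$. Then $\|E(S^2+\tau^2)^{-1}\|\le1/2$, and so $\|(S^2+E+\tau^2)^{-1}\|\le2(\lambda^2+\tau^2)^{-1}$. From the formula $S=\frac2\pi\int_0^\infty S^2(S^2+\tau^2)^{-1}d\tau$ on $D(L)$, we get
\[
e^\beta Se^{-\beta}-S=\frac2\pi\int_0^\infty\tau^2(S^2+E+\tau^2)^{-1}E(S^2+\tau^2)^{-1}d\tau .
\]
Applied to $\eta$, the right side has norm at most
\[CM\|S\eta\|\int_0^\infty\frac{\tau^2\,d\tau}{(\lambda^2+\tau^2)^{2}}\le C\|S\eta\|.\]
Now take $\eta=e^\beta z$.
\end{proof}

\end{document}
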